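\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{MainTheorem}{Theorem}
\newtheorem{MainCorollary}[MainTheorem]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sP}{\mathsf P}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\Isom}{\mathsf{Isom}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\End}{\mathsf{End}}
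\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\Teich}{\mathsf{Teich}}
\newcommand{\MCG}{\mathsf{MCG}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Oo}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\mtrx}[1]{\begin{pmatrix}#1\end{pmatrix}}
\newcommand{\smtrx}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Dense surface group representations with proper energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sG$ be the connected isometry group of an irreducible symmetric space of noncompact type, other than the real hyperbolic spaces of dimension two and three. For every closed oriented surface of genus at least two, we construct a nonempty open set of representations into $\sG$ which have dense image and proper energy function on Teichm\"uller space, and on which the mapping class group acts properly discontinuously. For $\SL(3,\R)$, we also show that the open set defined by uniform eigenvalue gaps along simple closed curves has a connected component without Anosov representations.

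The proof has two parts. We find dense representations of a pair of pants with parabolic boundary, and we glue them along long collars.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$, with fundamental group $\Gamma$ and Teichm\"uller space $\Teich(S)$. Let $X$ be an irreducible Riemannian symmetric space of noncompact type, and let $\sG=\Isom_0(X)$. A representation $\rho:\Gamma\to\sG$ has an \emph{energy function}
\[\Ee_\rho:\Teich(S)\to\R~,\qquad \Ee_\rho(\Sigma)=\inf_f\ \frac12\int_\Sigma|df|^2~,\]
where $f$ runs over the smooth $\rho$-equivariant maps $\widetilde\Sigma\to X$. These functions are one of the main tools for studying the action of the mapping class group $\MCG(S)$ on $\Hom(\Gamma,\sG)/\sG$.

Goldman and Wentworth \cite{GoW} proved that convex cocompact representations have proper energy, and deduced that $\MCG(S)$ acts properly discontinuously on the set of their conjugacy classes. Both facts extend to Anosov representations \cite{Lab08,GW12}. All of these representations are discrete and faithful. This leads to a basic question, versions of which are discussed in \cite{GoW,Gol,Can,TW}: for which groups $\sG$ does properness of the energy, or proper discontinuity of the action, force discreteness?

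For $\PSL(2,\R)$ and $\PSL(2,\C)$, conjectures of Goldman \cite{Gol} predict that the action is proper only on the Fuchsian and quasi-Fuchsian representations. In support of this, a discrete embedding into $\SL(2,\C)$ with proper energy is quasi-Fuchsian \cite{GoW}. On the other hand, Minsky \cite{Min13} found domains of discontinuity containing dense representations of free groups, and Lee \cite{Lee} extended his method to non-orientable surfaces. For closed orientable surfaces, domains of discontinuity larger than the set of Anosov representations were found by Tholozan and Wang \cite{TW} for $\SL(d,\C)$ with $d\geq4$, and by Remfort-Aurat \cite{RA} for $\mathsf{PU}(2,1)$. These constructions start from special discrete groups in which a non-simple curve is parabolic.

We answer the question for every $X$ other than $\HH^2$ and $\HH^3$, in every genus.

\begin{MainTheorem}\label{thm:main}
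Let $\Gamma$ be the fundamental group of a closed oriented surface $S$ of genus $g\geq2$. Let $X$ be an irreducible symmetric space of noncompact type which is not homothetic to $\HH^2$ or $\HH^3$, and let $\sG=\Isom_0(X)$. There is a nonempty open set $\Omega\subset\Hom(\Gamma,\sG)$, invariant under conjugation and under $\Aut(\Gamma)$, such that
\begin{enumerate}
\item every $\rho\in\Omega$ has dense image in $\sG$,
\item for every $\rho\in\Omega$, the energy function $\Ee_\rho$ is proper,
\item $\MCG(S)$ acts properly discontinuously on $\Omega/\sG$.
\end{enumerate}
The same holds for $X=\HH^3$ if $\sG$ is the full isometry group $\Isom(\HH^3)$.
\end{MainTheorem}

Density is meant in the Lie group topology. The set $\Omega$ lies in a domain of discontinuity which also contains the Anosov representations (Definition \ref{def:D}). Thus we have the following.

\begin{MainCorollary}\label{cor:main}
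For $\sG$ as in Theorem \ref{thm:main}, there is a domain of discontinuity for $\MCG(S)$ in $\Hom(\Gamma,\sG)/\sG$ which contains all Anosov representations, and in which the discrete representations are not dense.
\end{MainCorollary}

\begin{Remark}
We do not know of earlier examples for the groups $\SO_0(n,1)$ with $n\geq4$, or for $\SL(3,\R)$. Our examples in $\Isom(\HH^3)$ contain orientation reversing isometries, and they are close in spirit to those of Lee.
\end{Remark}

\begin{Remark}
We prove nothing about $\PSL(2,\R)$ and $\PSL(2,\C)$. In particular, we do not decide Goldman's conjectures for these two groups. Theorem \ref{thm:main} shows that they are the only adjoint simple groups for which statements of this kind can hold.
\end{Remark}

\subsection{Exotic components for $\SL(3,\R)$}
Let $\Dd_3\subset\Hom(\Gamma,\SL(3,\R))$ be the set of representations for which the ratio of the two largest eigenvalue moduli of a simple closed curve grows exponentially with its length, locally uniformly in the representation. This is a version, for closed curves, of the simple Anosov condition of \cite{TW}. The set $\Dd_3$ is open, and $\MCG(S)$ acts properly discontinuously on its quotient by conjugation. Part of this domain cannot be reached by deforming Anosov representations inside it.

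\begin{MainTheorem}\label{thm:exotic}
For every $g\geq2$, the set $\Dd_3$ has a connected component which contains representations with dense image and contains no Anosov representation.
\end{MainTheorem}

\subsection{Pairs of pants and long collars}
We start with representations of a pair of pants whose boundary elements are parabolic. We deform these elements to hyperbolic elements of small translation length, and glue the pants by half-turns in a copy of $\PSL(2,\R)$. This imitates the classical opening of a node (see, for example, \cite{Kra}). Each time a curve crosses a collar, its holonomy is multiplied by a matrix which is almost of rank one, however many times the curve twists. A product of such matrices grows as long as consecutive factors are transverse.

A pair of pants contains only six isotopy classes of essential simple arcs. Hence finitely many transversality conditions control all simple closed curves, and these conditions have nothing to do with discreteness. In $\PSL(2,\R)$ and $\PSL(2,\C)$ nothing is gained, since an irreducible pants group with three parabolic boundary elements is conjugate to the thrice punctured sphere group. In $\SL(3,\R)$, $\SU(2,1)$ and $\Isom(\HH^3)$ such groups have moduli, and some of them are dense. Every $\sG$ in Theorem \ref{thm:main} receives a homomorphism with finite kernel from one of these three groups.

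\subsection{Organization of the paper}
Section \ref{sec:prelim} relates simple closed curves to the energy function and collects the Lie theory we need. The representations of a pair of pants are constructed in Section \ref{sec:pants}, and they are glued in Section \ref{sec:gluing}. We prove Theorem \ref{thm:main} and Corollary \ref{cor:main} in Section \ref{sec:dense}, and Theorem \ref{thm:exotic} in Section \ref{sec:exotic}.

\section{Simple curves, energy and Lie groups}\label{sec:prelim}

In this section we reduce the two properness statements to an estimate on simple closed curves, and we introduce three model groups. From now on, $\sG$ is one of the groups in Theorem \ref{thm:main}. Its Lie algebra $\fg$ is simple over $\R$, and $\sG$ is an open subgroup of $\Aut(\fg)$.

\subsection{Simple closed curves and the energy function}
Fix a hyperbolic structure $\Sigma_0$ on $S$, and let $|\gamma|$ be the length of the closed geodesic associated to $\gamma\in\Gamma$. We call $\gamma$ \emph{simple} if it is nontrivial and freely homotopic to an embedded loop. For $h\in\sG$, set $\ell(h)=\inf_{x\in X}d(x,hx)$.

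Let $V$ be a Euclidean vector space of dimension at least two. We order the eigenvalues of $A\in\GL(V)$ so that $|\lambda_1(A)|\geq|\lambda_2(A)|\geq\cdots$, and we set
\[\nu(A)=\frac{|\lambda_1(A)|}{|\lambda_2(A)|}\qquad\text{and}\qquad\mu(A)=\frac{\|A\|^2}{\|\Lambda^2A\|}~,\]
using operator norms. We say that $A$ is \emph{proximal} if $\nu(A)>1$.

\begin{Definition}\label{def:D}
Let $\Dd\subset\Hom(\Gamma,\sG)$ be the set of representations $\rho$ for which there are a neighborhood $U$ of $\rho$ and $\kappa>0$ such that
\begin{equation}\label{eq:displace}
\ell(\rho'(\gamma))\geq\kappa|\gamma|\qquad\text{for all $\rho'\in U$ and all simple $\gamma$.}
\end{equation}
For a linear representation $\tau:\sG\to\GL(V)$, define $\Dd_\tau$ in the same way, with $\log\nu(\tau\rho'(\gamma))$ in place of $\ell(\rho'(\gamma))$. For the standard representation of $\SL(3,\R)$ we write $\Dd_3$.
\end{Definition}

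These sets are open and invariant under conjugation. They are invariant under $\Aut(\Gamma)$, because every automorphism of $\Gamma$ is induced by a diffeomorphism of $S$. Anosov representations are quasi-isometric embeddings with locally uniform constants \cite[Section 5]{GW12}, so they belong to $\Dd$.

\begin{Lemma}\label{lem:inclusion}
For every $\tau$ we have $\Dd_\tau\subset\Dd$.
\end{Lemma}
\begin{proof}
Fix $o\in X$. The Cartan decomposition gives a constant $C$ with $\log\|\tau(h)\|\leq C\,d(o,ho)+C$ for all $h\in\sG$. Applying this to the powers of $h$, we get $\log|\lambda_1(\tau(h))|\leq C\ell(h)$. If $n=\dim V$, then
\[1=|\det\tau(h)|\leq|\lambda_1(\tau(h))|^n\,\nu(\tau(h))^{1-n}~.\]
Hence $\log\nu(\tau(h))\leq2C\ell(h)$.
\end{proof}

The next proposition follows from standard arguments; compare \cite{Min92,Lab08,Min13}. Let $d_T$ denote the Teichm\"uller distance.

\begin{Proposition}\label{prop:proper}
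The group $\MCG(S)$ acts properly discontinuously on $\Dd/\sG$. For every $\rho\in\Dd$, the function $\Ee_\rho$ is proper. More precisely, there is $c>0$ such that
\[c\,e^{2d_T(\Sigma_0,\Sigma)}\leq\Ee_\rho(\Sigma)\leq c^{-1}e^{2d_T(\Sigma_0,\Sigma)}\qquad\text{for all }\Sigma\in\Teich(S)~.\]
\end{Proposition}
\begin{proof}
Since $\Dd$ is locally compact and the quotient map is open, a compact subset of $\Dd/\sG$ is contained in the image of a compact set $K\subset\Dd$. Inequality \eqref{eq:displace} holds on $K$ with a single $\kappa$. Choose simple curves $\gamma_1,\dots,\gamma_m$ which fill $S$, and a constant $C$ with $\ell(\rho(\gamma_j))\leq C$ for all $j$ and all $\rho\in K$. If $\rho\in K$ and $\rho\circ\psi$ is conjugate to an element of $K$, then $|\psi(\gamma_j)|\leq C/\kappa$ for all $j$. Only finitely many mapping classes $\psi$ have this property.

Precomposition with a quasiconformal diffeomorphism multiplies the energy by at most its dilatation. Thus $\Ee_\rho(\Sigma')\leq e^{2d_T(\Sigma,\Sigma')}\Ee_\rho(\Sigma)$, which gives continuity and the upper bound.

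For the lower bound, let $\gamma$ be simple, and consider a flat cylinder of circumference $1$ and height $M$, conformally embedded in $\Sigma$ with core $\gamma$. An equivariant map sends a lift of each horizontal circle to a path of length at least $\ell(\rho(\gamma))$. By the Cauchy--Schwarz inequality, its energy is at least $M\ell(\rho(\gamma))^2/2$. The supremum of the possible $M$ is the reciprocal of the extremal length $\Ext_\Sigma(\gamma)$, so
\[\Ee_\rho(\Sigma)\geq\frac{\kappa^2|\gamma|^2}{2\Ext_\Sigma(\gamma)}~.\]
By Kerckhoff \cite{Ker}, the ratio $|\gamma|^2/\Ext_{\Sigma_0}(\gamma)$ extends to a positive continuous function on the compact space of projective measured foliations, and
\[\sup_{\gamma\text{ simple}}\frac{\Ext_{\Sigma_0}(\gamma)}{\Ext_\Sigma(\gamma)}=e^{2d_T(\Sigma_0,\Sigma)}~.\]
This proves the lower bound. Since closed balls for $d_T$ are compact, $\Ee_\rho$ is proper.
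\end{proof}

\subsection{Dense subgroups}
We will use the following criterion, which goes back to Kuranishi.

\begin{Theorem}[{\cite[Theorem 2.1]{BG}}]\label{thm:BG}
A connected semisimple Lie group has a neighborhood of the identity, on which the logarithm is defined, with the following property. Elements of this neighborhood generate a dense subgroup whenever their logarithms generate the Lie algebra.
\end{Theorem}

\begin{Corollary}\label{cor:open}
In a semisimple Lie group with finitely many components, generating a dense subgroup is an open condition on finite tuples.
\end{Corollary}
\begin{proof}
Given such a tuple, choose a word in its entries in every component of the group. Choose also finitely many words in the neighborhood of Theorem \ref{thm:BG} whose logarithms form a basis of the Lie algebra. Both properties persist for nearby tuples.
\end{proof}

\subsection{The groups $\SL(3,\R)$, $\SU(2,1)$ and $\Isom(\HH^3)$}
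We denote by $\sH$ any of these three groups and by $\fh$ its Lie algebra. Each comes with an embedding $\varphi:\PSL(2,\R)\to\sH$, a minimal parabolic subgroup $\sP$, and elements $m_1,m_2,m_3\in\sP$ which commute with the image of $\varphi$ and satisfy $m_i^2=1$. We write $e_{ij}$ for the elementary matrices, and $u=\smtrx{1&1\\0&1}$.

\medskip
\noindent\textbf{The groups $\SL(3,\R)$ and $\SU(2,1)$:}
Define $\SU(2,1)$ by the Hermitian matrix $e_{13}-e_{22}+e_{31}$, and set $N=e_{12}+e_{23}$. Let $\varphi$ be the irreducible representation with
\[\varphi(u)=\exp N\qquad\text{and}\qquad\varphi(\diag(t,t^{-1}))=\diag(t^2,1,t^{-2})~.\]
Its image lies in both groups. Let $\sP$ be the upper triangular subgroup, and set $m_1=m_2=m_3=1$.

In both groups, every regular unipotent element is conjugate to $\varphi(u)$. For $\SL(3,\R)$, this follows from the Jordan form and $\GL(3,\R)=\R^*\times\SL(3,\R)$. In $\SU(2,1)$, such an element is conjugate to $\exp(ze_{12}+\bar ze_{23}+ite_{13})$ with $z\neq0$ and $t\in\R$. A diagonal conjugation makes $z=1$, and a unipotent conjugation then makes $t=0$.

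\medskip
\noindent\textbf{The group $\Isom(\HH^3)$:}
We view it as the group of M\"obius and anti-M\"obius transformations of $\C\cup\{\infty\}$. Let $\varphi$ be the inclusion and $\sP$ the stabilizer of $\infty$. Let $m_1=m_2$ be complex conjugation, and set $m_3=1$.

\medskip
Points of $\sH/\sP$ are called \emph{flags}. Set $w=\varphi\smtrx{0&1\\-1&0}$. Two flags $k\sP$ and $k'\sP$ are \emph{transverse} if $k^{-1}k'\in\sP w\sP$. For $\SU(2,1)$ and $\Isom(\HH^3)$, this just means that they are distinct. For $\SL(3,\R)$, it means that the line of each flag is not contained in the plane of the other.

\begin{Lemma}\label{lem:iota}
For one of the three groups $\sH$, there is a continuous homomorphism $\iota:\sH\to\sG$ with finite kernel.
\end{Lemma}
\begin{proof}
For $\sG=\Isom(\HH^3)$ we take the identity, so assume that $\sG$ is connected. If $\fg$ contains $\mathfrak{sl}(3,\R)$ or $\mathfrak{su}(2,1)$, the adjoint action of this subalgebra on $\fg\otimes\C$ integrates to $\SL(3,\C)$. Restricting to the real form gives $\iota$.

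Consider the restricted root system of $\fg$. If it is not reduced, $\fg$ contains $\mathfrak{su}(2,1)$ \cite[Chapter IX, Section 3]{Hel}. If it is reduced, $\fg$ contains a split subalgebra with the same root system \cite[Th\'eor\`eme 7.2]{BT}. This subalgebra contains $\mathfrak{sl}(3,\R)$ unless the type is $A_1$ or $B_2$. By the classification, the remaining algebras are
\[\mathfrak{so}(n,1)\ \ (n\geq4)~,\qquad\mathfrak{so}(n,2)\ \ (n\geq3)~,\qquad\mathfrak{so}(5,\C)~,\qquad\mathfrak{sp}(2,2)~.\]
The last one contains $\mathfrak{su}(2,1)$. In the other cases, $\SO_0(4,1)$ or $\SO_0(3,2)$ embeds in $\sG$. Identify $\Isom(\HH^3)$ with the subgroup of $\mathsf O(3,1)$ preserving each sheet of the hyperboloid. It embeds in $\SO_0(4,1)$ by $A\mapsto A\oplus\det A$, and in $\SO_0(3,2)$ by $A\mapsto(\det A)(A\oplus1)$.
\end{proof}

We fix such an $\iota$, taking the identity when $\sG=\SL(3,\R)$, and we regard $\fh$ as a subalgebra of $\fg$. A representation $\tau:\sG\to\GL(V)$ with $\dim V\geq2$ is \emph{adapted} if $\tau\iota\varphi(\diag(2,\frac12))$ is proximal. An example is $\Lambda^q\fg$, where $q$ is the multiplicity of the largest eigenvalue of $\iota\varphi(\diag(2,\frac12))$ on $\fg$. Another is the standard representation of $\SL(3,\R)$. For $h\in\sH$ we write $\hat h=\tau(\iota(h))$.

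\begin{Lemma}\label{lem:E}
Let $\tau$ be adapted. There are $d,C>0$ and a rank one endomorphism $E=p\otimes\omega$, with $p\in V$ and $\omega\in V^*$, such that
\begin{enumerate}
\item $\omega(\hat hp)\neq0$ for all $h\in\sP w\sP$, and $\hat m_iE=\pm E$,
\item if $A=L(e_{12}+R)\in\SL(2,\R)$ with $L\geq1$ and $\|R\|\leq1$, then
\[\big\|L^{-d}\,\widehat{\varphi(A)}-E\big\|\leq C(\|R\|+L^{-1})~.\]
\end{enumerate}
For the standard representation of $\SL(3,\R)$, we have $d=2$ and $E=N^2/2$.
\end{Lemma}
\begin{proof}
As a $\PSL(2,\R)$-module, $V$ is a sum of symmetric powers $\mathrm{Sym}^j(\R^2)$. Since $\tau$ is adapted, the largest exponent $d$ is positive and occurs once. Let $E$ be $\mathrm{Sym}^d(e_{12})$ on this summand and zero on the others. The matrix $A$ acts on $\mathrm{Sym}^j(\R^2)$ by $L^j\,\mathrm{Sym}^j(e_{12}+R)$, which proves (2). Applying (2) to $u^n$ with $n\to\infty$ gives the last assertion.

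The image $\R p$ of $E$ is the highest weight line, and $\ker\omega$ is the sum of all weight spaces except the lowest. The group $\sP$ is the product of the centralizer of $\varphi(\diag(2,\frac12))$ and of a unipotent group whose Lie algebra raises weights. Hence it preserves $\R p$ and $\ker\omega$. Since $\hat wp$ spans the lowest weight line, $\omega(\hat hp)\neq0$ for $h\in\sP w\sP$. Finally, $m_i\in\sP$ and $m_i^2=1$ imply $\hat m_ip=\pm p$.
\end{proof}

\section{Pairs of pants with parabolic boundary}\label{sec:pants}

In this section we construct the building blocks of our representations.

\begin{Definition}\label{def:admissible}
Let $a_1,a_2,a_3\in\sH$ satisfy
\[a_1a_2a_3=1\qquad\text{and}\qquad a_i=k_i\,m_i\varphi(u)\,k_i^{-1}\]
for some $k_i\in\sH$. The flag $F_i=k_i\sP$ is the unique flag fixed by $a_i$. The triple is \emph{admissible} if
\begin{enumerate}
\item for all $i\neq j$, the flag $F_i$ is transverse to $F_j$ and to $a_jF_i$,
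\item no nonzero vector of $\fh$ is fixed by both $\Ad a_1$ and $\Ad a_2$.
\end{enumerate}
\end{Definition}

\begin{Remark}\label{rem:indices}
The flag $F_i$ is transverse to $hF_i$ if and only if it is transverse to $h^{-1}F_i$. Moreover, $a_{i+2}F_i=a_{i+1}^{-1}F_i$, with indices modulo $3$. So, for each $i$, it suffices to check the condition on $a_jF_i$ for one $j\neq i$.
\end{Remark}

\subsection{The case $\sH=\Isom(\HH^3)$}

\begin{Proposition}\label{prop:H3}
The group $\Isom(\HH^3)$ contains an admissible triple which generates a dense subgroup.
\end{Proposition}
\begin{proof}
Set $s=-4/(1+9i)$. Then $s\notin\R$, $|s|<\frac12$ and $|s|^2+4\operatorname{Re}s=0$. Define
\[a_1(z)=\bar z+1~,\qquad a_3(z)=\frac z{sz+1}~,\qquad a_2=a_1^{-1}a_3^{-1}~.\]
We have $a_1=m_1\varphi(u)$, and $a_3$ is conjugate to $\varphi(u)$. The map $a_2^{-1}$ is $z\mapsto A\cdot\bar z$ with $A=\smtrx{1&1\\s&1+s}$, and its square is given by $A\bar A$. This matrix has trace $2+4\operatorname{Re}s+|s|^2=2$ and upper right entry $2+\bar s\neq0$, so it is parabolic. If we move its fixed point to $\infty$, then $a_2$ becomes an orientation reversing similarity whose square is a nontrivial translation. This is a glide reflection, so $a_2$ is conjugate to $m_2\varphi(u)$.

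By Shimizu's lemma \cite{Shi}, the elements $a_1^2=\exp(2e_{12})$ and $a_3=\exp(se_{21})$ generate a nondiscrete group, because $0<|2s|<1$. Let $\fl\neq0$ be the Lie algebra of its closure. The logarithm of a unipotent operator is a polynomial in that operator, so $e_{12}$ and $se_{21}$ normalize $\fl$. Since $s\notin\R$, these two elements generate $\mathfrak{sl}(2,\C)$ as a real Lie algebra. Thus $\fl$ is an ideal, and $\fl=\fh$. As $a_1$ reverses orientation, the triple generates a dense subgroup.

Density implies condition (2). If condition (1) failed, two of the $a_i$ would have a common fixed point on the sphere, and this point would be fixed by the whole group.
\end{proof}

\subsection{The cases $\sH=\SL(3,\R)$ and $\sH=\SU(2,1)$}
Let $x,y$ be nonzero complex numbers with
\begin{equation}\label{eq:conic}
(x+4)(y+4)=16~.
\end{equation}
Set $N'=xe_{21}+ye_{32}$, and consider
\begin{equation}\label{eq:triple}
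a_1=\exp N=\mtrx{1&1&\frac12\\0&1&1\\0&0&1}~,\qquad a_2=\exp N'=\mtrx{1&0&0\\x&1&0\\\frac{xy}2&y&1}~,
\end{equation}
together with $a_3=(a_1a_2)^{-1}$. These matrices lie in $\SL(3,\R)$ when $x$ and $y$ are real, and in $\SU(2,1)$ when $y=\bar x$. In both cases \eqref{eq:conic} has nonzero solutions arbitrarily close to $(0,0)$. Unipotent triples in $\SU(2,1)$ were studied by Parker and Will \cite{PW}.

\begin{Proposition}\label{prop:SL3}
In both cases, the triple $(a_1,a_2,a_3)$ is admissible. If $(x,y)$ is close enough to $(0,0)$, it generates a dense subgroup of $\sH$.
\end{Proposition}
\begin{proof}
Both $a_1a_2$ and its inverse have trace $3+x+y+xy/4$, which equals $3$ by \eqref{eq:conic}. Hence $a_3$ is unipotent. It is regular, because
\[a_1^{-1}(a_1a_2-1)=\mtrx{0&1&-\frac12\\x&0&1\\\frac{xy}2&y&0}\]
has rank two. So all three $a_i$ are conjugate in $\sH$ to $\varphi(u)$.

The element $a_i$ fixes the column vector $p_i$ and the row vector $\omega_i$ given by
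\begin{align*}
p_1&=(1,0,0)^T~,&p_2&=(0,0,1)^T~,&p_3&=(-2,x,2x)^T~,\\
\omega_1&=(0,0,1)~,&\omega_2&=(1,0,0)~,&\omega_3&=(-2y,y,2)~.
\end{align*}
The flag $F_i$ consists of the line spanned by $p_i$ and the plane $\ker\omega_i$. We have $\omega_i(p_j)\neq0$ for $i\neq j$, and
\[\omega_1(a_2^{\pm1}p_1)=\frac{xy}2~,\qquad\omega_2(a_1^{\pm1}p_2)=\frac12~,\qquad\omega_3(a_1^{\pm1}p_3)=-2xy~.\]
By Remark \ref{rem:indices}, this proves condition (1). A matrix commuting with $a_1$ is a polynomial in $N$, and a matrix commuting with $a_2$ is lower triangular. So a matrix commuting with both is scalar, which proves (2).

Suppose that $(x,y)$ is close to $(0,0)$. Then $x\neq y$ by \eqref{eq:conic}. The matrix $[N,N']=\diag(x,y-x,-y)$ acts on $e_{12}$ and $e_{23}$ with the distinct eigenvalues $2x-y$ and $2y-x$. It follows that the complex Lie algebra generated by $N$ and $N'$ contains $e_{12},e_{23},e_{21},e_{32}$. Hence $N$ and $N'$ generate the real form $\fh$. Conjugation by $\diag(\delta,1,\delta^{-1})\in\sH$, with $\delta=|x|^{1/2}$, replaces them by $\delta N$ and $\delta^{-1}N'$. Both tend to $0$ with $x$, so Theorem \ref{thm:BG} applies.
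\end{proof}

\subsection{Opening the cusps}
For $\eps>0$, consider the following elements of $\PSL(2,\R)$:
\[u_\eps=\exp\mtrx{0&1\\\eps^2&0}=\mtrx{\cosh\eps&\eps^{-1}\sinh\eps\\\eps\sinh\eps&\cosh\eps}~,\qquad w_\eps=\mtrx{0&\eps^{-1}\\-\eps&0}~.\]
The element $u_\eps$ is hyperbolic and tends to $u$ as $\eps\to0$. The element $w_\eps$ is a half-turn about a point on the axis of $u_\eps$, so $w_\eps^2=1$ and $u_\eps w_\eps=w_\eps u_\eps^{-1}$. For every $n\in\Z$,
\begin{equation}\label{eq:collar}
u_\eps^nw_\eps=\frac{\cosh n\eps}\eps\mtrx{-\eps\tanh n\eps&1\\-\eps^2&\eps\tanh n\eps}~.
\end{equation}
The last matrix tends to $e_{12}$ as $\eps\to0$, \emph{uniformly in $n$}.

\begin{Lemma}\label{lem:deform}
Let $(a_1,a_2,a_3)$ be admissible. For small $\eps>0$, there are $k_i(\eps)\in\sH$, tending to $k_i$ as $\eps\to0$, such that the elements
\[a_i(\eps)=k_i(\eps)\,m_i\varphi(u_\eps)\,k_i(\eps)^{-1}\]
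satisfy $a_1(\eps)a_2(\eps)a_3(\eps)=1$.
\end{Lemma}
\begin{proof}
By the implicit function theorem, it is enough to show that the map $(h_1,h_2,h_3)\mapsto\prod_ih_ia_ih_i^{-1}$ is a submersion at $(1,1,1)$. Its differential is
\[(Z_1,Z_2,Z_3)\mapsto(1-\Ad a_1)Z_1+\Ad a_1(1-\Ad a_2)Z_2+\Ad(a_1a_2)(1-\Ad a_3)Z_3~.\]
A vector which is orthogonal to the image for the Killing form is fixed by $\Ad a_1$, and then also by $\Ad a_2$. It vanishes by admissibility.
\end{proof}

\section{Gluing}\label{sec:gluing}

In this section we glue admissible triples to a representation of $\Gamma$, and we show that it lies in $\Dd_\tau$.

\subsection{Simple curves and pairs of pants}\label{sec:graph}
Let $Y$ be an oriented pair of pants with oriented boundary curves $\partial_1,\partial_2,\partial_3$. Choose an embedded tripod whose legs $\delta_i$ join a base point to the curves $\partial_i$. We compose paths from left to right, and we label the boundary so that the loops $\alpha_i=\delta_i\partial_i\delta_i^{-1}$ satisfy $\alpha_1\alpha_2\alpha_3=1$.

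Take a cycle with $2g-2$ vertices, and color its edges alternately $1$ and $2$. Add an edge of color $3$ parallel to each edge of color $1$. For each vertex $v$, take a copy $Y_v$ of $Y$. For each edge of color $i$, glue the corresponding copies of $\partial_i$, reversing orientation and matching the endpoints of the legs. The result is a closed oriented surface of genus $g$, which we identify with $S$. The glued curves are called \emph{cuffs}.

For an oriented edge $e$ of color $i$ from $v$ to $v'$, set $t_e=\delta_{v,i}\delta_{v',i}^{-1}$. Let $\Pi$ be the fundamental groupoid of $S$ on the base points of the pants. By van Kampen's theorem, it is generated by the $\alpha_{v,i}$ and the $t_e$, subject to
\begin{equation}\label{eq:relations}
\alpha_{v,1}\alpha_{v,2}\alpha_{v,3}=1~,\qquad t_{\bar e}=t_e^{-1}~,\qquad\alpha_{v,i}t_e=t_e\alpha_{v',i}^{-1}~,
\end{equation}
where $\bar e$ is the reversed edge. We base $\Gamma$ in a fixed pair of pants $Y_{v_0}$. The choice of a spanning tree identifies $\Hom(\Pi,\sG)$ with $\Hom(\Gamma,\sG)\times\sG^{2g-3}$. In particular, restriction from $\Pi$ to $\Gamma$ is an open map.

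\begin{Lemma}\label{lem:normal}
Let $\gamma$ be simple and not homotopic to a cuff. There is a closed edge path $e_1,\dots,e_r$, where $e_s$ has color $i_s$ and runs from $v_s$ to $v_{s+1}$, such that $\gamma$ is freely homotopic to
\begin{equation}\label{eq:normal}
\prod_{s=1}^r\alpha_{v_s,i_s}^{n_s}\,t_{e_s}\,\sigma_s~,\qquad n_s\in\Z~.
\end{equation}
Here $\sigma_s=1$ if $i_s\neq i_{s+1}$, and $\sigma_s=\alpha_{v_{s+1},i_s+1}^{\pm1}$ if $i_s=i_{s+1}$. Moreover, $|\gamma|\leq C_0\sum_s(1+|n_s|)$ for a constant $C_0$ independent of $\gamma$.
\end{Lemma}
\begin{proof}
Put $\gamma$ in minimal position with the cuffs. They cut it into $r\geq1$ essential simple arcs. In a pair of pants, such an arc is determined, up to orientation and up to isotopy moving its endpoints along the boundary, by the boundary components containing its endpoints \cite[Expos\'e 2]{FLP}. The arc from $\partial_i$ to $\partial_j$ is represented by $\delta_i^{-1}\delta_j$ when $i\neq j$, and by $\delta_i^{-1}\alpha_{i+1}^{\pm1}\delta_i$ when $i=j$. Moving the endpoints contributes a power of the cuff at each crossing, and this gives \eqref{eq:normal}. The last assertion follows by measuring the length of the loop \eqref{eq:normal}.
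\end{proof}

\subsection{Products of matrices}
We need two elementary lemmas, of a kind familiar from the theory of proximal elements (see \cite{Ben}).

\begin{Lemma}\label{lem:cone}
Let $p\in V$, and let $\Nn$ be a finite set of endomorphisms which have image $\R p$ and do not vanish on $p$. There are $\delta,c>0$ such that, if each of $A_1,\dots,A_r$ is within distance $\delta$ of $\pm\Nn$, then $A_1\cdots A_r$ has spectral radius at least $c^r$.
\end{Lemma}
\begin{proof}
Write the elements of $\pm\Nn$ as $p\otimes\beta$, and choose $c>0$ with $|\beta(p)|\geq3c$ for all of them. Fix $f\in V^*$ with $f(p)=1$, and consider the cone
\[\mathcal C=\{v\in V\ :\ \|v-f(v)p\|\leq\eta|f(v)|\}~.\]
We choose $\eta>0$ so small that $|\beta(v)|\geq2c|f(v)|$ on $\mathcal C$ for all $\beta$. If $A=p\otimes\beta+R$ with $\|R\|\leq\delta$, and $v\in\mathcal C$, then
\[Av=\beta(v)p+Rv\qquad\text{with}\qquad\|Rv\|\leq\delta(\|p\|+\eta)|f(v)|~.\]
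For small $\delta$, this gives $Av\in\mathcal C$ and $|f(Av)|\geq c|f(v)|$. Hence $|f((A_1\cdots A_r)^mp)|\geq c^{rm}$ for all $m\geq1$.
\end{proof}

\begin{Lemma}\label{lem:stable}
Let $A,B\in\GL(V)$, with $A$ and $A^{-1}$ proximal. Suppose that an open set $\Oo\subset\mathbb P(\End V)$ contains the closure of $\{[A^nB]\}_{n\in\Z}$, and that $\inf_n\mu(A^nB)>K>0$. Then there is $\kappa>0$ such that, for all $(A',B')$ near $(A,B)$ and all $n\in\Z$,
\[[A'^nB']\in\Oo\qquad\text{and}\qquad\mu(A'^nB')\geq Ke^{\kappa|n|}~.\]
\end{Lemma}
\begin{proof}
For $A'$ near $A$, the spectral projector $\pi(A')$ of $\lambda_1(A')$ has rank one and depends continuously on $A'$. There is $\theta\in(0,1)$ such that, for $n\geq1$,
\[A'^nB'=\lambda_1(A')^n\big(\pi(A')B'+O(\theta^n)\big)~,\]
uniformly near $(A,B)$. We have $[\pi(A)B]\in\Oo$ by assumption. The norm of $\pi(A')B'$ is bounded below, and $\Lambda^2(\pi(A')B')=0$. So there are $n_0$ and a neighborhood of $(A,B)$ on which $[A'^nB']\in\Oo$ and $\mu(A'^nB')\geq K\theta^{-n/2}$ for all $n\geq n_0$. Negative powers are treated in the same way. The finitely many remaining $n$ are handled by continuity, after decreasing $\kappa$ and the neighborhood.
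\end{proof}

\subsection{The glued representations}
Choose an admissible triple for each vertex $v$, and let $k_{v,i}(\eps)$ and $a_{v,i}(\eps)$ be given by Lemma \ref{lem:deform}. For an edge $e$ of color $i$ from $v$ to $v'$, set
\[\rho_\eps(\alpha_{v,i})=a_{v,i}(\eps)\qquad\text{and}\qquad\rho_\eps(t_e)=k_{v,i}(\eps)\,\varphi(w_\eps)\,k_{v',i}(\eps)^{-1}~.\]
The involution $\varphi(w_\eps)$ conjugates $m_i\varphi(u_\eps)$ to its inverse. Thus the relations \eqref{eq:relations} hold, and $\rho_\eps\in\Hom(\Pi,\sH)$.

\begin{Theorem}\label{thm:gluing}
Let $\tau$ be adapted. For all sufficiently small $\eps>0$, the restriction of $\iota\circ\rho_\eps$ to $\Gamma$ lies in $\Dd_\tau$.
\end{Theorem}
\begin{proof}
We first fix constants which do not depend on $\eps$. Let $\Mm\subset\GL(V)$ be the image under $\tau\iota$ of the finite set of elements
\[k_{v,i}^{-1}k_{v,j}\quad(i\neq j)\qquad\text{and}\qquad k_{v,i}^{-1}a_{v,i+1}^{\pm1}k_{v,i}~.\]
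By admissibility, these elements lie in $\sP w\sP$. By Lemma \ref{lem:E}, we have $EMp=\omega(Mp)p\neq0$ for $M\in\Mm$. Let $\delta$ and $c$ be the constants of Lemma \ref{lem:cone} for $\Nn=\{EM/\|E\|:M\in\Mm\}$. Choose an open neighborhood $\Oo$ of $[E]$ and a bounded open neighborhood $\Oo'$ of $\Mm$, such that $BM/\|B\|$ is within $\delta$ of $\pm\Nn$ whenever $[B]\in\Oo$ and $M\in\Oo'$. Let $C_1$ bound $\|\Lambda^2M\|$ on $\Oo'$, and set $K=2C_1/c^2$.

Next we choose $\eps$. Abbreviate $\hat k_{v,i}=\tau\iota(k_{v,i}(\eps))$. For $\rho\in\Hom(\Pi,\sG)$ and an edge $e$ of color $i$ from $v$ to $v'$, define
\[A_e(\rho)=\hat k_{v,i}^{-1}\,\tau\rho(\alpha_{v,i})\,\hat k_{v,i}\qquad\text{and}\qquad B_e(\rho)=\hat k_{v,i}^{-1}\,\tau\rho(t_e)\,\hat k_{v',i}~.\]
Let $\Mm(\rho)$ be the set of matrices $\hat k_{v,i}^{-1}\hat k_{v,j}$ with $i\neq j$, and $\hat k_{v,i}^{-1}\,\tau\rho(\alpha_{v,i+1})^{\pm1}\,\hat k_{v,i}$. For $\rho=\iota\circ\rho_\eps$, the matrices $A_e^{\pm1}$ are proximal, and
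\[A_e^nB_e=\hat m_i^{\,n}\,\tau\iota\varphi(u_\eps^nw_\eps)~.\]
By \eqref{eq:collar} and Lemma \ref{lem:E}, $[A_e^nB_e]$ tends to $[E]$ as $\eps\to0$, uniformly in $n$. Since $\Lambda^2E=0$, it follows that $\inf_n\mu(A_e^nB_e)\to\infty$. Thus, for all small $\eps$, every pair $(A_e,B_e)$ satisfies the hypotheses of Lemma \ref{lem:stable}, and $\Mm(\iota\circ\rho_\eps)\subset\Oo'$.

Fix such an $\eps$. By Lemma \ref{lem:stable}, there are $\kappa\in(0,\log2)$ and a neighborhood $U$ of $\iota\circ\rho_\eps$ in $\Hom(\Pi,\sG)$ such that, for all $\rho\in U$, all $e$ and all $n\in\Z$,
\[\Mm(\rho)\subset\Oo'~,\qquad[A_e(\rho)^nB_e(\rho)]\in\Oo~,\qquad\mu\big(A_e(\rho)^nB_e(\rho)\big)\geq Ke^{\kappa|n|}~.\]
Let $\rho\in U$, and let $\gamma$ be as in Lemma \ref{lem:normal}. Then $\tau\rho(\gamma)$ is conjugate to
\[T=B_1M_1\cdots B_rM_r~,\qquad\text{where}\quad B_s=A_{e_s}(\rho)^{n_s}B_{e_s}(\rho)\quad\text{and}\quad M_s\in\Mm(\rho)~.\]
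Lemma \ref{lem:cone} and the submultiplicativity of the norm give
\[|\lambda_1(T)|\geq c^r\prod_s\|B_s\|\qquad\text{and}\qquad|\lambda_1(T)\lambda_2(T)|\leq\|\Lambda^2T\|\leq C_1^r\prod_s\|\Lambda^2B_s\|~.\]
Therefore
\[\nu(T)=\frac{|\lambda_1(T)|^2}{|\lambda_1(T)\lambda_2(T)|}\geq\prod_s\frac{c^2}{C_1}\,\mu(B_s)\geq\prod_s2e^{\kappa|n_s|}\geq e^{\kappa|\gamma|/C_0}~.\]
It remains to treat the finitely many oriented cuffs. Their images are conjugate to the matrices $A_e(\rho)^{\pm1}$. After shrinking $U$, the function $\log\nu$ is bounded below on them by a positive constant. Since the restrictions of the elements of $U$ form a neighborhood in $\Hom(\Gamma,\sG)$, the theorem follows.
\end{proof}

\section{Representations with dense image}\label{sec:dense}

The representations of Theorem \ref{thm:gluing} take values in $\iota(\sH)$. In this section we bend them along two cuffs so that they become dense in $\sG$.

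\begin{Lemma}\label{lem:generate}
Assume that $\sG$ is connected. Let $b_1\in\sG$ be semisimple, and let $b_3$ be the image under $\iota$ of a conjugate of $\varphi(u_\eps)$. There are arbitrarily small $Z_1,Z_3\in\fg$, with $Z_i$ fixed by $\Ad b_i$, such that $\fh$, $Z_1$ and $Z_3$ generate $\fg$.
\end{Lemma}
\begin{proof}
The element $b_1$ lies in a maximal torus of the adjoint group of $\fg\otimes\C$. So its fixed subalgebra in $\fg$ is reductive of full rank, and contains a Cartan subalgebra $\ft$ of $\fg$. Choose a small $Z_1\in\ft$ on which the roots of $\fg\otimes\C$ take distinct nonzero values.

Only finitely many subalgebras contain $\ft$, since their complexifications are sums of $\ft\otimes\C$ and root spaces. Let $\fl_1,\dots,\fl_m$ be the proper subalgebras which contain both $\ft$ and $\fh$.

Let $\mathfrak z$ be the fixed subspace of $\Ad b_3$. The element $b_3$ is hyperbolic in a copy of $\PSL(2,\R)$ inside $\iota(\sH)$. Every irreducible finite dimensional $\PSL(2,\R)$-module has a nonzero vector of weight zero, so $\mathfrak z$ generates $\fg$ as an $\fh$-module. Hence no $\fl_j$ contains $\mathfrak z$, and we can choose a small $Z_3\in\mathfrak z$ outside all of them.

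Let $\fl$ be generated by $\fh$, $Z_1$ and $Z_3$. Its complexification is invariant under $\ad Z_1$, so it is the sum of a subspace of $\ft\otimes\C$ and of root spaces. Thus $\fl+\ft$ is a subalgebra in which $\fl$ is an ideal. By the choice of $Z_3$, we have $\fl+\ft=\fg$. Since $\fg$ is simple, $\fl=\fg$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Let $\Omega$ be the set of representations in $\Dd$ with dense image. It is invariant under conjugation and under $\Aut(\Gamma)$, and it is open by Corollary \ref{cor:open}. By Proposition \ref{prop:proper}, it has the three properties in the theorem. The corollary, for the domain $\Dd/\sG$, also follows once we know that $\Omega$ is nonempty.

At every vertex, use an admissible triple generating a dense subgroup of $\sH$, as given by Proposition \ref{prop:H3} or Proposition \ref{prop:SL3}. Fix a small $\eps>0$. By Theorem \ref{thm:gluing} and Lemma \ref{lem:inclusion}, $\iota\circ\rho_\eps$ lies in $\Dd$. By Corollary \ref{cor:open}, $\rho_\eps(\pi_1Y_{v_0})$ is dense in $\sH$. This finishes the proof for $\sG=\Isom(\HH^3)$, so we may assume that $\sG$ is connected.

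For $i=1,3$, let $e^i$ be the edge of color $i$ starting at $v_0$, and set $b_i=\iota\rho_\eps(\alpha_{v_0,i})$. The element $b_1$ is a product of two commuting semisimple elements, and $m_3=1$. So Lemma \ref{lem:generate} applies and gives $Z_1$ and $Z_3$. Define $\rho\in\Hom(\Pi,\sG)$ by
\[\rho(t_{e^i})=\exp(Z_i)\,\iota\rho_\eps(t_{e^i})\qquad(i=1,3)~,\]
by the inverse elements on the two reversed edges, and by $\iota\circ\rho_\eps$ on all other generators. The relations \eqref{eq:relations} hold because $\exp Z_i$ commutes with $b_i$. If the $Z_i$ are small enough, the restriction of $\rho$ to $\Gamma$ lies in $\Dd$.

Let $\sG'$ be the closure of $\rho(\Gamma)$, and let $\fg'$ be its Lie algebra. We have $\iota(\sH)\subset\sG'$. The graph stays connected when $e^1$ and $e^3$ are removed. Closing up $t_{e^i}$ by a path which avoids these two edges, we find an element of $\rho(\Gamma)$ in $\exp(Z_i)\iota(\sH)$. Hence $\exp Z_i\in\sG'$. For small $Z_i$, the operator $\ad Z_i$ is a power series in $\Ad(\exp Z_i)-1$, so $Z_i$ normalizes $\fg'$. The normalizer of $\fg'$ then contains $\fh$, $Z_1$ and $Z_3$, so it equals $\fg$. Thus $\fg'$ is a nonzero ideal, and $\sG'=\sG$.
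\end{proof}

\section{Exotic components for $\SL(3,\R)$}\label{sec:exotic}

In this section we prove Theorem \ref{thm:exotic}. If $\rho\in\Dd_3$ and $\gamma$ is simple, then $\rho(\gamma)$ and its inverse are proximal. So $\rho(\gamma)$ has three real eigenvalues with distinct moduli, and the sign of $\lambda_2(\rho(\gamma))$ is constant on each connected component of $\Dd_3$.

For Anosov representations, this sign is controlled by a first Stiefel--Whitney class. The use of such classes is due to Guichard and Wienhard \cite{GW10}.

\begin{Lemma}\label{lem:sign}
If $\rho:\Gamma\to\SL(3,\R)$ is Anosov, then $\lambda_2(\rho(\gamma))>0$ for every simple $\gamma$.
\end{Lemma}
\begin{proof}
Every nontrivial element of $\rho(\Gamma)$ is proximal, and there is a continuous equivariant map $\xi:\partial\Gamma\to\R\mathbb P^2$ sending the attracting fixed point of each $\gamma\neq1$ to the attracting line of $\rho(\gamma)$ \cite{Lab06,GW12}. To a unit tangent vector of $\widetilde S$, assign the image under $\xi$ of its forward endpoint. This defines a real line bundle over the unit tangent bundle of $S$.

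The restriction of this bundle to the closed orbit of the geodesic flow associated to $\gamma$ is orientable if and only if $\lambda_1(\rho(\gamma))>0$. Rotation of the fibers by $\pi$ is homotopic to the identity, and it maps this orbit to the orbit associated to $\gamma^{-1}$. Hence $\lambda_1(\rho(\gamma))$ and $\lambda_1(\rho(\gamma)^{-1})=\lambda_3(\rho(\gamma))^{-1}$ have the same sign. The lemma follows, since the determinant is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exotic}]
We use the triples \eqref{eq:triple}, with real parameters $(x_v,y_v)$ depending on the vertex. At $v_0$, take a solution of \eqref{eq:conic} so close to $(0,0)$ that the triple generates a dense subgroup. Then
\[x_{v_0}y_{v_0}=-\frac{4x_{v_0}^2}{x_{v_0}+4}<0~.\]
At every other vertex, take $x_v=y_v=-8$. By Proposition \ref{prop:SL3}, Theorem \ref{thm:gluing} and Corollary \ref{cor:open}, the representation $\rho_\eps$ lies in $\Dd_3$ and has dense image for small $\eps$.

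Let $e_1,\dots,e_r$, with $r=2g-2$, be the cycle of edges of colors $1$ and $2$. The loop $\gamma=t_{e_1}\cdots t_{e_r}$ meets each pair of pants in a single embedded arc and crosses a cuff exactly once, so it is simple. Its image $\rho_\eps(\gamma)$ is conjugate to $\prod_s\varphi(w_\eps)M_s(\eps)$. There is one factor for each vertex $v$, and the corresponding $M_s(\eps)$ tends to $M_s=(k_{v,1}^{-1}k_{v,2})^{\pm1}$.

By Lemma \ref{lem:E}, $\eps^2\varphi(w_\eps)$ tends to $E=p\otimes\omega=N^2/2$. So $\eps^{2r}$ times the product above tends to $\prod_sEM_s$, which has rank one and nonzero trace $\prod_s\omega(M_sp)$. The same argument applies to the inverse product, because $w_\eps^2=1$. Thus
\[\eps^{2r}\lambda_1(\rho_\eps(\gamma))\longrightarrow\prod_s\omega(M_sp)\qquad\text{and}\qquad\eps^{2r}\lambda_3(\rho_\eps(\gamma))^{-1}\longrightarrow\prod_s\omega(M_s^{-1}p)~.\]
For the factor associated to $v$, we compute
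\[\omega(M_sp)\,\omega(M_s^{-1}p)=\tr(EM_sEM_s^{-1})=\tfrac14\tr\big((\log a_{v,1})^2(\log a_{v,2})^2\big)=\frac{x_vy_v}4~.\]
Exactly one of these numbers is negative. Hence, for small $\eps$, the eigenvalues $\lambda_1$ and $\lambda_3$ of $\rho_\eps(\gamma)$ have opposite signs, and $\lambda_2(\rho_\eps(\gamma))<0$. This inequality holds on the whole connected component of $\Dd_3$ containing $\rho_\eps$. By Lemma \ref{lem:sign}, this component contains no Anosov representation.
\end{proof}

\end{document}
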